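# Improved Complexity for Nonsmooth Generalized Linear Models: An Online Learning Approach with Black-Box Subgradients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider minimizing an average of Lipschitz convex losses of linear predictions, such as the hinge loss or the absolute deviation, when only values and subgradients of the average can be queried. The best dimension-free bound known for this task is the $O(\varepsilon^{-2})$ bound of the subgradient method. Nesterov's smoothing reaches $O(\varepsilon^{-1})$, but it needs the individual losses. We give a randomized method that uses $\tilde O(\varepsilon^{-8/9})$ black-box queries, whatever the dimension and the number of losses. The method has two levels. An online learner proposes points and adapts to the unknown geometry of the subgradients. An outer scheme smooths the objective along one random line and moves slowly toward the proposals, so that old subgradients predict new ones. For $\lambda$-regularized support vector machines, this lowers the $O(1/(\lambda\varepsilon))$ query bound of bundle methods to $\tilde O((\lambda\varepsilon)^{-4/9})$. We also show that every randomized method needs $\Omega(\varepsilon^{-2/3})$ queries.

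## 1 Introduction

This paper concerns the number of subgradient queries needed to minimize a function of the form
$$f(x)=\frac1n\sum_{i=1}^n\phi_i(\langle a_i,x\rangle),$$
where each $\phi_i$ is convex and Lipschitz, but not smooth. Support vector machines, least absolute deviations and quantile regression all have this form. The subgradient method finds an $\varepsilon$-optimal point with $O(\varepsilon^{-2})$ queries. For general Lipschitz convex functions in high dimension, no method does better [NY83].

The standard way around this barrier is to leave the black-box model. Nesterov [Nes05] and Nemirovski [Nem04] obtained $O(\varepsilon^{-1})$ iterations by working with the data matrix and the individual losses. Recently, Karmarkar, O'Carroll and Sidford [KOS25, KOS26] went further for the related class of matrix games, and reached $\tilde O(\varepsilon^{-2/3})$ matrix-vector products. All of these methods choose which linear combination of the data they see. A subgradient oracle offers no such choice, since it weights each $a_i$ by the slope of its loss.

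Methods that use only values and subgradients of $f$ have been studied closely for support vector machines. With a regularizer $\frac\lambda2\|x\|^2$, the cutting-plane and bundle methods of [Joa06, TVSL10] need $O(1/(\lambda\varepsilon))$ queries, and their practical speed led to the conjecture that this bound could be improved. Zhang, Saha and Vishwanathan [ZSV10] showed that it is tight for those methods, even for the hinge loss. They obtained the rate $O(\varepsilon^{-1/2})$ by opening the black box. Their lower bound applies to particular algorithms, while the lower bound of [NY83] uses a maximum of linear functions rather than an average of losses. Neither one decides whether some black-box method can match smoothing.

**Contributions.** We show that a black-box method can match smoothing and even surpass it. Our main result, Theorem 4.1, is a randomized method with query complexity $\tilde O(\varepsilon^{-8/9})$. The bound has no dependence on the dimension or on $n$, and it also holds for population risks. To our knowledge, no dimension-free bound below $O(\varepsilon^{-2})$ was known for this class and oracle. For regularized problems we obtain $\tilde O((\lambda\varepsilon)^{-4/9})$ queries. Along the way we give a simple deterministic method with $O(\varepsilon^{-1}\log(1/\varepsilon))$ queries. We complement these results with an $\Omega(\varepsilon^{-2/3})$ lower bound for randomized methods. The exact exponent remains open, and our bounds count queries rather than arithmetic operations.

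### 1.1 Additional Related Work

**Black-box rates beyond the worst case.** Randomized smoothing [DBW12] reduces the number of sequential rounds, but it still uses order $\varepsilon^{-2}$ queries. Better bounds hold when the subgradients have small local variation [DG24] or span a low-dimensional space [Gla26]; we assume neither. The closest black-box results are those of [BGMM26, MG26]. They obtain rates such as $\tilde O(1/T)$ when the domain and the set of subgradients are not dual to each other. Our deterministic bound is an instance of the same phenomenon, with an unknown ellipsoid as the set of subgradients. It uses the fact that a matrix of bounded trace has few large eigenvalues, which is also central to [KOS25, KOS26]. The exponent $8/9$ appears in [KOS25] as well, for a different problem and oracle.

**Sources of our tools.** Our learner combines Gaussian-weighted centroids, as in [BKLLS20], with the entropic barrier [BE15]. Barriers and centroid cuts were combined in [DJLPY22] to handle several oracles. Taking short steps toward the points of a cutting-plane model is familiar from accelerated level methods [Lan15]. Triggering a full pass by a coin flip comes from loopless variance reduction [KHR20]. Our lower bound uses the Wishart conditioning technique of [BHSW20].

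## 2 Preliminaries and Background

Our problem is
$$\min_{x\in\mathcal X}f(x),$$
with minimizer $x^*$ and optimal value $f^*$. A *query* at any $x\in\mathbb R^d$ returns $f(x)$ and a subgradient $g(x)\in\partial f(x)$. Vector norms are Euclidean, and logarithms are natural unless a base is shown.

**Assumption 2.1** (Generalized linear structure). There is a probability distribution $\pi$ over pairs $(a,\phi)$ such that $f(x)=\mathbb E_\pi[\phi(\langle a,x\rangle)]$. Here $a\in\mathbb R^d$, the function $\phi:\mathbb R\to\mathbb R$ is convex and $1$-Lipschitz, $\mathbb E_\pi|\phi(0)|<\infty$, and $\mathbb E_\pi\|a\|\le G$.

**Assumption 2.2** (Bounded domain). The set $\mathcal X$ is closed and convex, and $0\in\mathcal X\subseteq\{x:\|x\|\le R\}$.

The algorithm knows $\mathcal X$, $G$ and $R$, but nothing else about $\pi$. If two functions satisfy Assumption 2.1 with constants $G_1$ and $G_2$, then their sum satisfies it with $G_1+G_2$.

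By rescaling, we take $G=R=1$ in the analysis. We may also assume that $\|a\|=1$ almost surely. To arrange this, replace $(a,\phi)$ by $a/\|a\|$ and $t\mapsto(\phi(\|a\|t)-\phi(0))/\|a\|$, reweight $\pi$ by $\|a\|$, and put the missing mass on the zero loss. This changes $f$ only by a constant.

We use the interchange of subdifferential and expectation [RW82]. Every $g\in\partial f(x)$ can be written as
$$g=\mathbb E_\pi[s\,a]\quad\text{for a measurable }s\in\partial\phi(\langle a,x\rangle)\subseteq[-1,1].\tag{1}$$
For finite sums this is the usual sum rule.

### 2.1 Optimization as an Online Cutting Game

For a positive semidefinite matrix $S$, define the ellipsoid
$$\mathcal E(S)=\{S^{1/2}v:\|v\|\le1\}=\{w:\langle w,u\rangle^2\le u^\top Su\ \text{ for all }u\}.$$
Let $\xi$ be a bounded random variable under $\pi$, and let $\omega$ be an integrable weight bounded below by a positive constant. The Cauchy–Schwarz inequality gives
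$$\mathbb E_\pi[\xi a]\in\sqrt{\mathbb E_\pi[\omega\xi^2]}\cdot\mathcal E\big(\mathbb E_\pi[aa^\top/\omega]\big).\tag{2}$$
Taking $\omega=1$ shows that all subgradients lie in $\mathcal E(\mathbb E_\pi[aa^\top])$. The matrix $\mathbb E_\pi[aa^\top]$ is unknown, but its trace is $1$. We will need a slightly more general notion.

**Definition 2.1.** A set of vectors is *$(m,\beta)$-thin* if it lies in $V+\mathcal E(S)$ for some subspace $V$ with $\dim V\le m$ and some $S\succeq0$ with $\operatorname{tr}S\le\beta^2$.

Our method turns subgradients into cuts that separate a proposed point from $x^*$. Some cuts take many more queries to find than others, so we group them into classes with different penalties.

> **Online Learning Problem.** There are finitely many classes $c$, each with a known penalty $W_c>0$ and a known parameter $\beta_c\ge1$. In rounds $t=1,\dots,T$:
>
> - The learner proposes $z_t\in\mathcal X$.
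> - The environment either passes or presents a *cut* $w_t\in\mathbb R^d$ together with a class $c$.
> - If a cut is presented, the learner pays $W_c$.
>
> A cut is *valid* if $\langle w_t,z_t-x^*\rangle\ge1$.
>
> **Goal:** Keep the total penalty small as long as the cuts are valid.

## 3 Proposed Algorithm

Section 3.1 gives a learner whose total penalty is controlled by the thinness of each class. Section 3.2 shows how to produce cuts that are much thinner than raw subgradients. Section 3.3 combines the two.

### 3.1 Learning the Geometry: A Weighted Centroid Method

For each class $c$, let $\gamma_c$ be the Gaussian measure $N(0,I/\lambda_c)$, where $\lambda_c=4\beta_c\log(4T)$. The learner maintains a polyhedron $K_c$, initially $\mathbb R^d$, and the convex function
$$\Phi_c(u)=\sup_{\eta\in\mathbb R^d}\Big\{\langle\eta,u\rangle-\log\int_{K_c}e^{\langle\eta,v\rangle}\,d\gamma_c(v)\Big\}.$$

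> **Subroutine 1: Weighted centroid learner**
>
> 1. Propose a minimizer $z_t$ of $\Phi=\sum_cW_c\Phi_c$ over $\mathcal X$. If $\Phi$ is infinite on all of $\mathcal X$, propose $0$.
> 2. On receiving a cut $w_t$ of class $c$, set $K_c\leftarrow K_c\cap\{v:\langle w_t,v-z_t\rangle\le0\}$.

With one class and no constraint, $z_t$ is the Gaussian centroid of $K_c$. In general, each class has an exponential tilt of its measure whose centroid is $z_t$. A cut of class $c$ therefore raises $\min_{\mathcal X}\Phi$ by a constant multiple of $W_c$. This leads to the following guarantee, proved in Appendix A.

**Proposition 3.1.** *Let $\Gamma\ge1$. Suppose that in some initial segment of the $T$ rounds, every cut is valid and has norm at most $\Gamma$, and the cuts of each class $c$ form an $(m_c,\beta_c)$-thin set. Then the total penalty in this segment is at most*
$$7\log(4T\Gamma)\sum_cW_c(m_c+\beta_c).$$

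The learner is not told the subspaces or ellipsoids in Definition 2.1, and they may be chosen in hindsight. A single class already matches smoothing up to a logarithm.

**Corollary 3.2.** *Under Assumptions 2.1 and 2.2, with $\kappa=GR/\varepsilon\ge2$, a deterministic method finds an $\varepsilon$-optimal point with $O(\kappa\log\kappa)$ queries.*

*Proof.* Use one class with $W=1$ and $\beta=1/\varepsilon$, and present $w_t=g(z_t)/\varepsilon$ in every round. By (2), these cuts are $(0,\beta)$-thin. If no $z_t$ is $\varepsilon$-optimal, they are all valid, so $T\le7\varepsilon^{-1}\log(4T/\varepsilon)$. This is false for $T=\lceil C\varepsilon^{-1}\log(1/\varepsilon)\rceil$ with a large constant $C$. Hence the best $z_t$ is $\varepsilon$-optimal. ∎

*Remark 3.1.* This proof uses only that the subgradients lie in an ellipsoid of trace $1$, and for that larger class it is nearly optimal. In dimension $m$, every $m^{-1/2}$-Lipschitz convex function has its subgradients in $\mathcal E(I/m)$. Such functions need $\Omega(m)$ queries at an accuracy of order $1/m$, even with randomization [NY83, GKNS21]. To go below $1/\varepsilon$ we must use more of Assumption 2.1.

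### 3.2 Predicting Subgradients: Smoothing Along One Line

Suppose that every cut is close to a multiple of a previously stored subgradient. The stored subgradients can then be placed in the subspace $V$, and only the prediction errors contribute to $\beta$. The difficulty is that a constant fraction of the losses may sit at their kinks, so that even nearby points have very different subgradients. We address this by shifting the point along a random line. A typical loss is near a given kink for only a few of the shifts.

Fix a target accuracy $\Delta\in(0,1]$ and an integer $k\ge1$. Let $\sigma=\Delta/64$ and draw $\theta\sim N(0,I)$. Define
$$f_j(u)=f\Big(u+\frac{j\sigma}k\theta\Big),\qquad g_j(u)=g\Big(u+\frac{j\sigma}k\theta\Big),\qquad F=\frac1k\sum_{j=1}^kf_j.$$
A *sweep* at $x$ queries $f_j(x)$ and $g_j(x)$ for $j=0,\dots,k+1$. It yields $f(x)$, $F(x)$, and the numbers
$$\mu_j=\frac1k+\langle g_{j+1}(x)-g_{j-1}(x),\theta\rangle,\qquad j=1,\dots,k.$$
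The number $\mu_j$ measures the mass of the kinks near the $j$-th shift.

For the analysis, write $\zeta=\langle a,\theta\rangle$ and
$$S_\theta=\mathbb E_\pi\Big[\frac{aa^\top}{|\zeta|+1/k}\Big],\qquad H=5(1+\log k).$$
We call $\theta$ *good* if $\mathbb E_\pi|\zeta|\le4$ and $\operatorname{tr}S_\theta\le H$. The next lemma is proved in Appendix B.

**Lemma 3.3.** *The direction $\theta$ is good with probability at least $3/5$. If it is good, the following hold for all $x,y\in\mathbb R^d$ and $1\le j\le k$, with $\mu_j$ computed at $x$.*

*(a) $|f_j(x)-f(x)|\le\Delta/16$.*

*(b) $\mu_j\ge1/k$ and $\sum_{j=1}^k\mu_j\le17$.*

*(c) With $D=f_j(x)-f_j(y)-\langle g_j(y),x-y\rangle$, we have*
$$g_j(y)-g_j(x)\in\sqrt{4\mu_j+2kD/\sigma}\cdot\mathcal E(S_\theta).$$

By (b), the average of the $\mu_j$ is $O(1/k)$. So when $D$ is small, the prediction error in (c) is typically about $\sqrt k$ times smaller than the bound for a raw subgradient. The lemma holds for all points at once, which lets the iterates depend on $\theta$.

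### 3.3 The Complete Method

The method runs in epochs, each of which aims to reduce the optimality gap from $2\Delta$ to $\Delta$. An epoch maintains an *anchor* $x$, at which a sweep is stored. Given a proposal $z$, it considers a short step $y=x+\tau(z-x)$. There are three cases.

- If $f(z)$ is very large, then $g(z)$ is a deep cut. We call it a *far cut*.
- If the step decreases $F$ enough, the anchor can move to $y$.
- Otherwise some of the $f_j$ fail to decrease enough, and their subgradients at $y$ are cuts that the anchor predicts well. We call these *near cuts*.

A sweep in every iteration would be too expensive. We therefore sample one shift, and sweep only with probability $1/k$. The parameters are
$$L=\lceil2\Delta^{-1/9}\rceil,\qquad k=L^2,\qquad\tau=L^{-5}.$$
The learner has one far class, and one near class for each integer $i$ with $1/(68k)\le2^i\le3L$. Their penalties and parameters are
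$$W_{\rm far}=1,\quad\beta_{\rm far}=1+\frac1{L\Delta},\qquad W_i=2^i,\quad\beta_i=1+\frac{40\sqrt H}{2^iL\Delta}.\tag{3}$$

> **Algorithm 1: One epoch**
>
> **Input:** $x_0\in\mathcal X$, accuracy $\Delta$, number of iterations $T$.
>
> **Initialize:** Draw $\theta$ and start Subroutine 1. Set $x=x_0$, sweep at $x$, and record $x_0$.
>
> **For** $t=1,\dots,T$:
>
> 1. Get a proposal $z$ and set $y=x+\tau(z-x)$. Query and record $z$ and $y$.
> 2. If $f(z)>f(x)+L\Delta$, present the far cut $g(z)/(L\Delta)$ and go to the next iteration.
> 3. Draw $j\in\{1,\dots,k\}$ with probability proportional to $\mu_j$. Query $f_j(y)$ and $g_j(y)$, and set
> $$Y_j=1+\frac{f_j(y)-f_j(x)}{\tau\Delta}.$$
> 4. If $Y_j>1/2$, present the cut $2g_j(y)/(\Delta Y_j)$ in the near class $i=\lfloor\log_2(Y_j/(k\mu_j))\rfloor$, provided this class exists. Otherwise pass.
> 5. With probability $1/k$, sweep at $y$. If this sweep shows $F(y)\le F(x)-\tau\Delta/4$, set $x\leftarrow y$ and keep the new sweep.
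>
> **Return** the recorded point with the smallest value of $f$.

*Remark 3.2.* When few shifts yield a cut, we rarely draw one of them. But if $F$ does not decrease enough, those few shifts have large $Y_j$, so their cuts are deep. The class in step 4 charges the learner more for such cuts, which keeps the expected penalty per iteration above a constant.

*Remark 3.3.* All recorded points lie in $\mathcal X$. The shifted queries may lie outside $\mathcal X$, where Assumption 2.1 still defines $f$.

## 4 Complexity Analysis

We first bound the number of queries on a bounded domain, and then treat regularized problems.

### 4.1 Convergence Rate

The full method starts at $0$ and runs through $\Delta=1/2,1/4,\dots$ until $\Delta\le\varepsilon$. For each $\Delta$ it runs logarithmically many independent epochs and keeps the best output.

**Theorem 4.1.** *Suppose Assumptions 2.1 and 2.2 hold. Let $\kappa=GR/\varepsilon\ge2$ and $\delta\in(0,1/2)$. There is a randomized method that, with probability at least $1-\delta$, returns $\hat x\in\mathcal X$ with $f(\hat x)\le f^*+\varepsilon$. Its number of queries is*
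$$O\Big(\kappa^{8/9}\,\log^{5/2}\kappa\;\log\frac{\log(2\kappa)}\delta\Big),$$
*where the implied constant is absolute.*

*Proof sketch.* The complete proof is in Appendix C. Call iteration $t$ *unsuccessful* if every point recorded up to and including its step 1 has value greater than $f^*+\Delta$. Define the progress $\Pi_t$ as the learner's penalty in iteration $t$, plus $k$ if the anchor moves. The first lemma limits the total progress of unsuccessful iterations.

**Lemma 4.2.** *Suppose $\theta$ is good, $f(x_0)\le f^*+2\Delta$, and iteration $t$ is unsuccessful. Then the following hold through the end of iteration $t$.*

*(a) There are at most $5L^5$ anchors.*

*(b) Whenever $Y_j>1/2$ in step 4, the required class exists. Every cut is valid and has norm at most $4/\Delta$.*

*(c) The far cuts are $(0,\beta_{\rm far})$-thin, and the near cuts of class $i$ are $(5L^7,\beta_i)$-thin.*

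The second lemma says that each unsuccessful iteration makes constant progress on average.

**Lemma 4.3.** *Under the hypotheses of Lemma 4.2, the expectation of $\Pi_t$, given the history through step 1 of iteration $t$, is at least $1/136$.*

By Proposition 3.1 and Lemma 4.2, the total progress of the unsuccessful iterations is
$$\tilde O\Big(L^8+\frac1{L\Delta}\Big).$$
The first term pays for the stored subgradients, and the second for the far cuts and prediction errors. Our choice of $L$ makes both terms $\tilde O(\Delta^{-8/9})$. By Lemma 4.3, this also bounds the expected number of unsuccessful iterations. Each iteration uses $O(1)$ queries on average. ∎

### 4.2 Regularized Problems

A known regularizer can be moved into the domain by adding one variable. Restarts then give the following bound for the setting of [Joa06, TVSL10, ZSV10]. The proof is in Appendix C.4.

**Corollary 4.4.** *Suppose Assumption 2.1 holds, $\lambda>0$, and $\varepsilon\le G^2/(4\lambda)$. An $\varepsilon$-optimal point of $f(x)+\frac\lambda2\|x\|^2$ over $\mathbb R^d$ can be found with probability at least $1-\delta$ using*
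$$\tilde O\Big(\Big(\frac{G^2}{\lambda\varepsilon}\Big)^{4/9}\Big)$$
*queries to $f$. The hidden factors are polylogarithmic in $G^2/(\lambda\varepsilon)$ and $1/\delta$.*

## 5 A Lower Bound and Concluding Remarks

We have shown that the $\varepsilon^{-2}$ barrier does not apply to generalized linear models, even when the objective is a black box. In number of oracle calls, subgradients suffice to go below the $\varepsilon^{-1}$ rate of smoothing. The next theorem, proved in Appendix D, limits how much further one can go.

**Theorem 5.1.** *For every sufficiently large $\kappa=GR/\varepsilon$, there is a dimension $d=\Theta(\kappa^{2/3})$ with the following property. Let $\mathcal X$ be the ball of radius $R$ in $\mathbb R^d$. Any randomized method that returns an $\varepsilon$-optimal point with probability at least $2/3$, for every $f$ satisfying Assumption 2.1, needs $\Omega(\kappa^{2/3})$ queries in the worst case. The queries may be anywhere in $\mathbb R^d$.*

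The optimal exponent therefore lies in $[2/3,8/9]$. For deterministic methods on matrix games, with matrix-vector products as the oracle, the answer is $2/3$ [KS25, KOS26]. We do not know whether subgradient queries can attain this exponent here. It also remains open whether a deterministic method can go below $\varepsilon^{-1}$, and whether Subroutine 1 can be replaced by an update with low arithmetic cost.

# Appendix

## A Proof of Proposition 3.1

We use Grünbaum's inequality for log-concave measures [LV07]. It states that a halfspace whose boundary passes through the mean of a log-concave probability density has mass at least $1/e$.

We first record two properties of $\Phi_c$, assuming that $K_c$ has nonempty interior.

If $u\notin\operatorname{int}K_c$, there is a vector $\eta$ with $\langle\eta,v-u\rangle<0$ for almost every $v\in K_c$. Scaling $\eta$ to infinity shows that $\Phi_c(u)=\infty$.

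If $u\in\operatorname{int}K_c$, the function $\eta\mapsto\log\int_{K_c}e^{\langle\eta,v-u\rangle}d\gamma_c(v)$ is strictly convex and coercive, so it has a unique minimizer $\eta$. Hence $\Phi_c$ is finite and differentiable at $u$, with gradient $\eta$. By first-order optimality, the probability measure proportional to $e^{\langle\eta,v\rangle}\mathbf 1_{K_c}(v)\,d\gamma_c(v)$ has mean $u$.

**Lemma A.1.** *Under the hypotheses of Proposition 3.1, throughout the segment we have*
$$\Phi_c(x^*)\le3(m_c+\beta_c)\log(4T\Gamma).$$

*Proof.* We drop the subscript $c$ from $m_c$, $\beta_c$, $\lambda_c$ and $\gamma_c$. Let $Q$ be the set of $v$ such that $|\langle w_t,v\rangle|\le1$ for every cut $w_t$ of this class so far. Since the cuts are valid, $x^*+Q\subseteq K_c$. For every $\eta$,
$$\int_{K_c}e^{\langle\eta,v\rangle}d\gamma(v)\ \ge\ e^{\langle\eta,x^*\rangle-\lambda\|x^*\|^2/2}\int_Qe^{\langle\eta-\lambda x^*,v\rangle}d\gamma(v)\ \ge\ e^{\langle\eta,x^*\rangle-\lambda/2}\,\gamma(Q).$$
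The last step uses $\|x^*\|\le1$, the symmetry of $Q$, and Jensen's inequality. Thus $\Phi_c(x^*)\le\lambda/2-\log\gamma(Q)$.

Let $V$ and $S$ be as in Definition 2.1. Let $U$ be spanned by $V$ and the top $\lceil\beta\rceil$ eigenvectors of $S$ (all of them if $\lceil\beta\rceil\ge d$). Then $\dim U\le m+2\beta$. The remaining eigenvalues are at most $\operatorname{tr}S/\beta\le\beta$. Writing $P$ for the orthogonal projection onto $U$, every cut therefore satisfies $\|(I-P)w_t\|^2\le\beta$.

Let $\tilde\gamma$ be the law of $Pv/\Gamma+(I-P)v$ for $v\sim\gamma$. Comparing densities gives $\tilde\gamma\le\Gamma^{\dim U}\gamma$. Under $\tilde\gamma$, each $\langle w_t,\cdot\rangle$ is a centered Gaussian with variance at most $(1+\beta)/\lambda\le2\beta/\lambda$. It exceeds $1$ in absolute value with probability at most $2e^{-\lambda/(4\beta)}=1/(2T)$. A union bound gives $\tilde\gamma(Q)\ge1/2$. Therefore
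$$\Phi_c(x^*)\le2\beta\log(4T)+\log2+(m+2\beta)\log\Gamma\le3(m+\beta)\log(4T\Gamma).\qquad∎$$

**Lemma A.2.** *Under the same hypotheses, a cut of class $c$ increases $\min_{\mathcal X}\Phi$ by at least $W_c\log\frac e{e-1}$.*

*Proof.* By Lemma A.1, $\Phi(x^*)$ is finite. Since $\Phi$ is lower semicontinuous and $\mathcal X$ is compact, the proposal $z$ is a minimizer with $\Phi(z)<\infty$. So $z$ lies in the interior of every $K_b$. Put $\eta_b=\nabla\Phi_b(z)$ for each class $b$. Optimality of $z$ gives
$$\sum_bW_b\langle\eta_b,u-z\rangle\ge0\qquad\text{for all }u\in\mathcal X.\tag{4}$$

The measure $e^{\langle\eta_c,v\rangle}\mathbf 1_{K_c}(v)\,d\gamma_c(v)$ is log-concave and has centroid $z$. By Grünbaum's inequality, the cut keeps at most a $1-1/e$ fraction of its mass. Using $\eta=\eta_c$ in the definition of the updated function $\Phi_c^+$, we get
$$\Phi_c^+(u)\ge\Phi_c(z)+\langle\eta_c,u-z\rangle+\log\frac e{e-1}.$$
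For $b\ne c$, convexity gives $\Phi_b(u)\ge\Phi_b(z)+\langle\eta_b,u-z\rangle$. Summing these inequalities with weights $W_b$ and applying (4) proves the claim. ∎

Initially $\Phi\ge0$, as the choice $\eta=0$ shows. By Lemma A.2, the total penalty is at most $\Phi(x^*)/\log\frac e{e-1}$, with $\Phi$ taken at the end of the segment. Lemma A.1 and the inequality $3/\log\frac e{e-1}<7$ now give Proposition 3.1. ∎

## B Proof of Lemma 3.3

For a fixed unit vector $a$, the variable $\zeta=\langle a,\theta\rangle$ is standard normal. Hence $\mathbb E_\theta|\zeta|\le4/5$, and
$$\mathbb E_\theta\frac1{|\zeta|+1/k}\le\sqrt{\frac2\pi}\int_0^1\frac{dt}{t+1/k}+\Pr(|\zeta|>1)\le1+\log k.$$
By Fubini's theorem and Markov's inequality, each of the two conditions for being good fails with probability at most $1/5$. From now on, assume that $\theta$ is good.

**Part (a).** Each $\phi$ is $1$-Lipschitz, so $|f_j(x)-f(x)|\le\sigma\,\mathbb E_\pi|\zeta|\le\Delta/16$.

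**Part (b).** Monotonicity of $\partial f$ gives $\mu_j\ge1/k$. By (1), every subgradient $g$ satisfies $|\langle g,\theta\rangle|\le4$. The sum telescopes, so
$$\sum_{j=1}^k\mu_j=1+\langle g_{k+1}(x)+g_k(x)-g_1(x)-g_0(x),\theta\rangle\le17.$$

**Part (c).** Put $h=\sigma/k$, $r=\langle a,x\rangle+jh\zeta$ and $r'=\langle a,y\rangle+jh\zeta$. Let $s\in\partial\phi(r)$ and $s'\in\partial\phi(r')$ represent $g_j(x)$ and $g_j(y)$ as in (1). The representations of $g_{j+1}(x)$ and $g_{j-1}(x)$, ordered according to the sign of $\zeta$, give slopes $s^\pm\in\partial\phi(r\pm h|\zeta|)$. Define
$$b=\phi(r)-\phi(r')-s'(r-r')\ge0.$$
Then $\mathbb E_\pi[b]=D$ and $\mathbb E_\pi[|\zeta|(s^+-s^-)]=\mu_j-1/k$. We claim that
$$|\zeta|\,|s'-s|\le|\zeta|(s^+-s^-)+b/h.\tag{5}$$

This is clear if $\zeta=0$. Otherwise $s^-\le s\le s^+$, so it is also clear if $s'\in[s^-,s^+]$. Suppose $s'>s^+$, and let $r^+=r+h|\zeta|$. The subgradient inequalities at $r'$ and $r^+$ read
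$$\phi(r^+)\ge\phi(r')+s'(r^+-r'),\qquad\phi(r)\ge\phi(r^+)+s^+(r-r^+).$$
Adding them gives $b\ge(s'-s^+)h|\zeta|$, and (5) follows. The case $s'<s^-$ is symmetric.

Since $|s'-s|\le2$, inequality (5) yields
$$\mathbb E_\pi\Big[\Big(|\zeta|+\frac1k\Big)(s'-s)^2\Big]\le2\Big(\mu_j-\frac1k\Big)+\frac{2kD}\sigma+\frac4k\le4\mu_j+\frac{2kD}\sigma.$$
Now apply (2) with $\xi=s'-s$ and $\omega=|\zeta|+1/k$. ∎

## C Proofs for Section 4

### C.1 Proof of Lemma 4.2

All iterations up to $t$ are unsuccessful. Note also that $L\ge2$ and $\tau\le1/32$.

**Anchors.** Every anchor $x$ is a recorded point, and $F$ decreases along the anchors. By Lemma 3.3(a),
$$f^*+\tfrac{15}{16}\Delta<F(x)\le F(x_0)\le f^*+\tfrac{33}{16}\Delta,\qquad\text{and so}\qquad f(x)\le f^*+\tfrac{17}8\Delta.\tag{6}$$
Each move decreases $F$ by at least $\tau\Delta/4$. Hence there are at most $4.5/\tau$ moves, and at most $5L^5$ anchors. This proves (a).

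**Far cuts.** A far cut is valid because
$$\langle g(z),z-x^*\rangle\ge f(z)-f^*\ge f(z)-f(x)>L\Delta.$$
Its norm is at most $1/(L\Delta)$. By (2) with $\omega=1$, the far cuts are $(0,\beta_{\rm far})$-thin.

**Near cuts.** Consider step 4 with $Y=Y_j>1/2$. Write $g=g_j(y)$ and $\alpha=\langle g,z-x\rangle/\Delta$. The quantity $D$ of Lemma 3.3(c) equals
$$D=\tau\Delta(\alpha-Y+1).$$
Since $D\ge0$, we have $\alpha\ge Y-1$.

For an upper bound on $\alpha$, recall that step 2 did not produce a cut and that $f(y)>f^*+\Delta$. Together with (6), this gives
$$(1-\tau)\Delta\alpha=\langle g,z-y\rangle\le f_j(z)-f_j(y)\le f(z)-f(y)+\frac\Delta8\le\Big(L+\frac54\Big)\Delta.$$
Hence $\alpha\le2L$. It follows that
$$Y\le3L\qquad\text{and}\qquad D\le3\tau\Delta L.\tag{7}$$
By Lemma 3.3(b), $1/(34k)<Y/(k\mu_j)\le3L$. So the class $i$ in step 4 exists.

Next we check validity. We have $\langle g,y-x^*\rangle\ge f_j(y)-f_j(x^*)\ge\frac78\Delta$. Therefore
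$$\frac{\langle g,z-x^*\rangle}\Delta\ge(1-\tau)(Y-1)+\frac78\ge\min\Big\{Y-1,\frac{Y-1}2\Big\}+\frac78\ge\frac Y2,$$
where the last step uses $Y>1/2$. So $w=2g/(\Delta Y)$ is valid, and $\|w\|\le4/\Delta$. This completes (b).

Finally, (7) gives $2kD/\sigma\le384/k\le384\mu_j$. By Lemma 3.3(c),
$$w-\frac{2g_j(x)}{\Delta Y}\in\frac{40\sqrt{\mu_j}}{\Delta Y}\,\mathcal E(S_\theta).$$
Since $Y\ge2^ik\mu_j$ and $\mu_j\ge1/k$, we have $\sqrt{\mu_j}/Y\le1/(2^iL)$. Let $V$ be the span of $g_1(x),\dots,g_k(x)$ over all anchors $x$, so that $\dim V\le5L^7$. Every cut of class $i$ lies in
$$V+\frac{40}{2^iL\Delta}\,\mathcal E(S_\theta).$$
Since $\operatorname{tr}S_\theta\le H$, this proves (c). ∎

### C.2 Proof of Lemma 4.3

If step 2 produces a far cut, then $\Pi_t=1$. Assume it does not.

If $F(y)\le F(x)-\tau\Delta/4$, the anchor moves with probability $1/k$. The expected progress is then at least $1$.

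In the remaining case, define $Y_j$ for every $j$ by the formula in step 3. Then
$$\frac1k\sum_{j=1}^kY_j=1+\frac{F(y)-F(x)}{\tau\Delta}>\frac34.$$
Index $j$ is drawn with probability at least $\mu_j/17$. If $Y_j>1/2$, then by Lemma 4.2(b) a cut is presented, and its penalty is at least $Y_j/(2k\mu_j)$. The expected penalty is therefore at least
$$\sum_{j:\,Y_j>1/2}\frac{\mu_j}{17}\cdot\frac{Y_j}{2k\mu_j}\ge\frac1{34k}\sum_{j=1}^k\Big(Y_j-\frac12\Big)\ge\frac1{136}.\qquad∎$$

### C.3 Proof of Theorem 4.1

**One epoch.** Suppose $f(x_0)\le f^*+2\Delta$, and condition on a good $\theta$. Let $U_t$ be the event that iteration $t$ is unsuccessful. These events decrease with $t$, and $U_t$ is determined by the history through step 1 of iteration $t$.

Let $N=O(\log L)$ be the number of near classes, and note that $\sum_i2^i\le6L$. Apply Proposition 3.1 and Lemma 4.2 up to the last unsuccessful iteration, with the parameters (3). On every run,
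$$\sum_{t=1}^T\Pi_t\mathbf 1_{U_t}\le B:=7\log\frac{16T}\Delta\Big(1+\frac1{L\Delta}+6L(5L^7+1)+\frac{40N\sqrt H}{L\Delta}\Big)+5L^7.$$
The last term accounts for the moves of the anchor. Since $2\Delta^{-1/9}\le L\le3\Delta^{-1/9}$,
$$B=O\Big(\Delta^{-8/9}\log^{3/2}\frac2\Delta\;\log\frac{16T}\Delta\Big).$$

By Lemma 4.3, the expectation of $\sum_t\Pi_t\mathbf 1_{U_t}$ is at least $T\Pr(U_T)/136$. Take
$$T=\Big\lceil C\Delta^{-8/9}\log^{5/2}\frac2\Delta\Big\rceil$$
with an absolute constant $C$ large enough that $T\ge1360B$. Then $\Pr(U_T)\le1/10$. Removing the conditioning on $\theta$, the epoch returns a $\Delta$-optimal point with probability at least $\frac35\cdot\frac9{10}=0.54$.

The expected number of sweeps in step 5 is at most $T/k$. We stop the epoch, and return the best recorded point, if this number is about to exceed $10T/k$. By Markov's inequality this happens with probability at most $1/10$. The stopped epoch succeeds with probability at least $2/5$, and it always uses at most
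$$3T+(k+2)(1+10T/k)=O(T)$$
queries.

**All epochs.** Let $n=\lceil\log_2(1/\varepsilon)\rceil$. The starting point $0$ has gap at most $1$. For $\Delta=2^{-1},\dots,2^{-n}$, run $\lceil2\log(n/\delta)\rceil$ independent epochs from the current point and keep the best output. If the current gap is at most $2\Delta$, this stage fails with probability at most $(3/5)^{2\log(n/\delta)}\le\delta/n$. So all stages succeed with probability at least $1-\delta$. Summing the geometrically increasing values of $T$ gives the stated bound. ∎

### C.4 Proof of Corollary 4.4

Write $\psi(x)=\frac\lambda2\|x\|^2$, and let $\bar x$ minimize $f+\psi$. Since $f$ is $G$-Lipschitz, $\|\bar x\|\le G/\lambda$, and the gap at $0$ is at most $G^2/(2\lambda)$.

Suppose $x_0$ has gap at most $2\Delta$, where $\Delta\le G^2/(4\lambda)$. By strong convexity,
$$\|\bar x-x_0\|\le\rho:=2\sqrt{\Delta/\lambda}\le G/\lambda.$$
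So $\psi$ is $3G$-Lipschitz on the ball of radius $\rho$ around $x_0$. Consider minimizing $f(x_0+u)+Gt$ over the known convex set
$$\{(u,t):\ \|u\|\le\rho,\ \ \psi(x_0+u)-\psi(x_0)\le Gt,\ \ t\le3\rho\}.$$
This set contains $0$ and lies in the ball of radius $4\rho$. The objective satisfies Assumption 2.1 with constant $2G$, and one query to it costs one query to $f$. Its minimum is $(f+\psi)(\bar x)-\psi(x_0)$, and a $\Delta$-optimal pair $(u,t)$ gives a point $x_0+u$ with gap at most $\Delta$.

Theorem 4.1 applies with $\kappa=8G\rho/\Delta=16G/\sqrt{\lambda\Delta}$. We halve $\Delta$ from $G^2/(4\lambda)$ until it is at most $\varepsilon$, and divide $\delta$ equally among the stages. Summing their costs proves the claim. ∎

## D Proof of Theorem 5.1

Take $G=R=1$ and $d=\lfloor(400\varepsilon)^{-2/3}\rfloor$, and assume $d\ge100$. For $\nu\in\{d-1,d\}$, let $A\in\mathbb R^{d\times\nu}$ have independent standard normal entries. Set $M=AA^\top$ and
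$$f(x)=\frac1{3d}\Big(\sqrt{x^\top Mx}-\frac{x_1}{10}\Big).$$
The value and a subgradient of $f$ at $x$ can be computed from the product $Mx$.

For $v\sim N(0,I_\nu)$, we have $\sqrt{x^\top Mx}=\sqrt{\pi/2}\;\mathbb E_v|\langle Av,x\rangle|$ and $\mathbb E_v\|Av\|\le\|A\|_F$. Hence $f$ satisfies Assumption 2.1 with $G=1$ whenever $\|A\|_F\le2d$. By Chebyshev's inequality, this event has probability at least $0.99$.

Suppose a method as in the theorem uses at most $q$ queries, where $q+1\le d/100$. We build a test that runs the method for at most $q$ queries, evaluates $f$ at its output $\hat x$, and accepts if $f(\hat x)<0$. The test uses at most $q+1$ products with $M$.

**The case $\nu=d-1$.** The kernel of $M$ is spanned by a uniformly random unit vector $u$. The density of $u_1$ is at most $\sqrt{d/(2\pi)}$, so $|u_1|\ge1/(10\sqrt d)$ with probability at least $0.92$. In that event $f^*\le-1/(300d^{3/2})<-\varepsilon$. The test therefore accepts with probability at least $\frac23\cdot0.91>0.6$.

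**The case $\nu=d$.** For all $x$, we have $x_1^2\le(M^{-1})_{11}\,x^\top Mx$. The variable $1/(M^{-1})_{11}$ is the squared distance from the first row of $A$ to the span of the other rows, so it has the $\chi_1^2$ distribution. With probability at least $0.92$ it is at least $1/100$, and then $f\ge0$ everywhere. The test accepts with probability at most $0.08$.

**The two cases are hard to distinguish.** Fix the internal randomness of the test. By Gram–Schmidt, we may assume that it multiplies $M$ by exactly $q+1$ adaptively chosen orthonormal vectors. After $i$ products, use an orthonormal basis that begins with these $i$ vectors. The first $i$ rows and columns of $M$ are then known.

We claim that, given the past, the Schur complement $M_i$ of the leading $i\times i$ block is distributed as $BB^\top$, where $B$ is a $(d-i)\times(\nu-i)$ standard normal matrix. This holds for $i=0$. Assume it holds for $i$. By rotation invariance, we may take the next query to be the first remaining basis vector. Its answer is determined by the past and the first column of $M_i$.

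Let $b$ be the first row of $B$, written as a column vector, and let $B'$ hold the other rows. The first column of $M_i$ is $(s_i,\sqrt{s_i}\,v_i)$, where
$$s_i=\|b\|^2\sim\chi^2_{\nu-i},\qquad v_i=B'b/\|b\|\sim N(0,I_{d-i-1}).$$
Moreover, $M_{i+1}=B'(I-bb^\top/\|b\|^2)B'^\top$. The variables $s_i$, $v_i$ and $M_{i+1}$ are independent, and $M_{i+1}$ has the required law. This completes the induction.

The transcript is thus a function of the independent variables $(s_i,v_i)_{i=0}^q$, and this function does not depend on $\nu$. Only the laws of the $s_i$ differ between the two cases. The density of $\chi^2_{m+1}$ relative to $\chi^2_m$ is $\sqrt s/\mathbb E\sqrt s$, where $s\sim\chi_m^2$. By Jensen's inequality,
$$\mathrm{KL}(\chi_m^2\,\|\,\chi_{m+1}^2)=\log\mathbb E\sqrt s-\tfrac12\mathbb E\log s\le\tfrac12\log\big(\mathbb E[s]\,\mathbb E[1/s]\big)=\tfrac12\log\frac m{m-2}\le\frac1{m-2}.$$
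Here $m=d-1-i$, so $m-2\ge d/2$. The total divergence is at most $2(q+1)/d\le1/50$. By Pinsker's inequality, the two acceptance probabilities differ by at most $0.1$, and this remains true after averaging over the internal randomness. This contradicts the two cases above. Hence $q>d/100-1=\Omega(\varepsilon^{-2/3})$. ∎
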